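\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\psum}{\sideset{}{'}\sum}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A note on the quantization of Hall conductance\\ for lattice fermions with Coulomb interaction}
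\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Hall conductance of gapped lattice fermions on a two-dimensional torus is quantized when the particles interact through the \emph{unscreened Coulomb potential}, or through $r^{-b}$ with any $b>0$. If the lowest $q$ energy levels are separated from the others by a gap, then the Kubo conductance on a torus of size $L$ lies within $\mO(L^{-\gamma})$ of a multiple of $1/q$, for some $\gamma>0$. The interaction may be strong, the system need not be periodic, the gap is assumed at a single value of the magnetic fluxes, and no flux average is taken. Parts of the proof resemble the off-diagonal map and the Chern--Simons lemma, as used by Teufel and Wesle, in a setting without quasi-locality. We also show that the same number is the charge transported in Laughlin's pump, that the Drude weight vanishes, and that the Lieb--Schultz--Mattis theorem holds for two-dimensional Coulomb systems.
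\end{abstract}

\section{Introduction}

A theory of the quantum Hall effect has to explain why the Hall conductance of a gapped system of interacting electrons is a rational multiple of $e^2/h$. Two kinds of mathematical argument are available. In the \emph{averaging approach} \cite{NTW85,AS85} the system lives on a torus threaded by two magnetic fluxes, and the conductance averaged over these fluxes is identified with a Chern number. Any interaction potential is allowed. However, the gap must stay open for all fluxes, and nothing follows about the conductance at a given flux. The \emph{locality approach} of Hastings and Michalakis \cite{HM15} removes both defects. It has been extended to degenerate ground states \cite{BBDF21} and to infinite systems \cite{KS20,BCFO24}, see also \cite{Fr26}, and for weak interactions there are in addition the results of \cite{GMP17,MMMTW26}. In exchange, the proofs known to us require interactions of finite range, or with decay faster than every power. This excludes the Coulomb repulsion, and also the $r^{-3}$ tail that remains when it is screened by a single gate.

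The restriction has a structural reason. The locality approach integrates the Heisenberg dynamics against a weight function whose Fourier transform is exactly proportional to $1/\w$ outside the gap, and such a function cannot decay exponentially. For slowly decaying power laws the Lieb--Robinson bounds grow exponentially in time and only give a logarithmic light cone \cite{HK06}, so that the integrated bound diverges. The potential $1/r$ is not even summable, and the usual Lieb--Robinson bounds do not apply to it at all.

In this note we prove quantization without averaging for Coulomb systems. A related work is that of Teufel and Wesle \cite{TW25}, which builds on \cite{WMMMT25}. For short-range systems they express the Hall conductance as the expectation of a commutator of two off-diagonal parts. They then show that this expectation survives both a locally generated automorphism (their Chern--Simons lemma) and a displacement of the potential steps. We find that analogues of these two invariance properties hold with very little locality, and that together they imply quantization.

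To state the results, consider on a torus of linear size $L$ the Hamiltonian
\[
H=\sum_x\Phi_x+\frac12\sum_{x,y}v(x,y)\,n_xn_y+\sum_x v_0(x)\,n_x\,.
\]
The terms $\Phi_x$ conserve charge and have finite range, the potential $v_0$ is arbitrary, and $v$ is for instance $\lambda/r$ with any fixed $\lambda$. Suppose that, at some fixed particle number, the lowest $q$ eigenvalues are separated from the rest by a gap $g$. Let $\sigma$ be the Hall conductance given by the Kubo formula in the uniform mixture of these $q$ states, in units of $e^2/h$. Theorem~\ref{thm:main} states that
\begin{equation}\label{eq:intro}
\Bigl|\,\sigma-\frac pq\,\Bigr|\le C\,L^{-\gamma}\qquad\text{for some }p\in\Z\,,
\end{equation}
where $C$ and $\gamma>0$ do not depend on $L$, $q$, $v_0$ or the particle number. The $q$ states need not be nearly degenerate or locally indistinguishable. Up to errors that vanish for large systems, we show moreover that $\sigma$
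\begin{itemize}
\item is constant within gapped phases (Theorem~\ref{thm:main}),
\item is given by a commutator of off-diagonal parts and does not depend on the macroscopic profile of the applied field (Theorem~\ref{thm:indep}),
\item and equals the charge that the Schr\"odinger evolution transports when one full flux quantum is inserted slowly (Theorem~\ref{thm:pump}).
\end{itemize}
On the way we prove that the gap forces the Drude weight and the persistent currents to vanish (Lemmas~\ref{lem:move} and~\ref{lem:flux}), which is Kohn's criterion for an insulator \cite{Kohn64}. We also obtain the Lieb--Schultz--Mattis theorem of Oshikawa and Hastings \cite{Osh00,Has04} for two-dimensional Coulomb systems (Theorem~\ref{thm:lsm}). The long-range versions of that theorem known to us \cite{Ma24,ZL24} require a much faster decay in two dimensions.

The proof of \eqref{eq:intro} has three steps. First, a hopping particle changes the charge distribution by a dipole. The electric field acting on it is unbounded as $L\to\infty$, but this field only rotates phases. The spreading of operators is governed by the dipole--dipole interaction $r^{-3}$, which is summable. As a consequence, iterated commutators of time-evolved extensive observables have norm $\mO(L^2)$.

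Second, we spread the fluxes over the whole torus, so that each flux derivative contributes a factor $1/L$. The curvature of the connection defined by the off-diagonal map involves two derivatives and is of order one. Its covariant derivative involves three and is small \emph{in operator norm}. This is our Chern--Simons lemma. Since only quantities of order one have to be approximated, an inexact off-diagonal map with Gaussian weight is sufficient.

Third, the same counting shows that the energy of the transported ground states is nearly a quadratic polynomial in the flux. Its leading coefficient is the Drude weight, which we show to be small by displacing a step. Hence inserting a flux quantum nearly preserves the ground state space, and a determinant yields the integer $p$.

Several ingredients come from earlier work. Quasi-adiabatic transport in flux space, Gaussian weights, and the comparison of energies after one flux quantum are due to Hastings \cite{Has04} and Hastings and Michalakis \cite{HM15}. Determinants on the ground state space are used in \cite{BBDF21}. Moving a flux away by a gauge transformation goes back to \cite{NT87,Wat18}, and comparing opposite twists is Bloch's argument, see \cite{BF20}. Multi-commutator bounds for summable interactions are developed in \cite{BP17}. Our power counting is that of the fluctuation algebras of \cite{GVV89}.

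Finally, we point out what is not proved. The gap is a hypothesis, as it is in \cite{HM15,BBDF21}. Its persistence is known for weak interactions of sufficiently fast decay \cite{DRS19}, but we do not verify it for any model with unscreened Coulomb interaction and $\sigma\neq0$. The error in \eqref{eq:intro} is a small power of $L$, whereas for short-range systems it is $\mO(L^{-\infty})$. The applied field must vary on the scale $L$, so atomically sharp steps are not covered. And the power counting is specific to two dimensions.

\section{Mathematical setup}

Let $L\le L_1,L_2\le 2L$ and $\Lambda:=\Z/L_1\Z\times\Z/L_2\Z$, equipped with the maximum distance $\dist$ and the closed balls $B_r(x)$. Each site carries $\nu$ fermionic orbitals, and $n_x$ is the number operator at $x$. All operators below conserve the total particle number. We restrict them to the $N$-particle subspace of Fock space, for an arbitrary fixed $N$. The operator, Hilbert--Schmidt and trace norms are written $\|\cdot\|$, $\|\cdot\|_\HS$ and $\|\cdot\|_{\tr}$.

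\begin{definition}\label{def:H}
Let $r_0\in\N$, $M>0$ and $s\in(0,1]$. A Hamiltonian
\[
H=\sum_{x\in\Lambda}\Phi_x+V\,,\qquad V=\frac12\sum_{x,y\in\Lambda}v(x,y)\,n_xn_y+\sum_{x\in\Lambda}v_0(x)\,n_x
\]
is of \emph{Coulomb type} if the following holds.
\begin{itemize}
\item[(i)] Each $\Phi_x$ is a self-adjoint, number conserving polynomial in the creation and annihilation operators of $B_{r_0}(x)$, with $\|\Phi_x\|\le M$.
\item[(ii)] The function $v_0$ is real, $v$ is real and symmetric, and for all $x\in\Lambda$ and $i,j\in\{1,2\}$
\begin{equation}\label{eq:v}
\sum_{y\in\Lambda}(1+\dist(x,y))^s\,\bigl|v(x+e_i,y+e_j)-v(x+e_i,y)-v(x,y+e_j)+v(x,y)\bigr|\le M\,.
\end{equation}
\end{itemize}
\end{definition}

Throughout, \emph{constants}, including those in $\mO(\cdot)$, depend only on $\nu,r_0,M,s$ and on the gap $g$ introduced below. We always assume that $L$ exceeds a sufficiently large constant.

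\begin{remark}
Let $r(x,y)^2:=\sum_j\bigl(\frac{L_j}{\pi}\sin\frac{\pi(x_j-y_j)}{L_j}\bigr)^2$ be the squared chordal distance. Put $v=\lambda r^{-b}$ for $x\ne y$ and take $v(x,x)$ bounded. The second differences of $v$ are bounded by a multiple of $(1+\dist(x,y))^{-2-b}$. Thus \eqref{eq:v} holds uniformly in $L$ for all $\lambda\in\R$, $b>0$ and $s<b$. The Ewald-summed Coulomb potential obeys the same bound with $b=1$. A neutralizing background and charged impurities can be put into $v_0$.
\end{remark}

Expanding $\Phi_x$ in a Fourier series with respect to the gauge transformations on $B_{r_0}(x)$ gives
\[
\sum_x\Phi_x=\sum_\alpha h_\alpha\,,\qquad [n_y,h_\alpha]=\delta_\alpha(y)\,h_\alpha\,,\qquad\|h_\alpha\|\le M\,.
\]
Here $\alpha=(x_\alpha,\delta_\alpha)$, and $\delta_\alpha:\Lambda\to\{-\nu,\dots,\nu\}$ is supported in $B_{r_0}(x_\alpha)$ and has sum zero. The operator $h_\alpha$ is even and supported in $B_{r_0}(x_\alpha)$, and $h_\alpha^*=h_{\bar\alpha}$ for $\bar\alpha:=(x_\alpha,-\delta_\alpha)$. The number of indices per site is bounded by a constant. We write $\langle\alpha,\beta\rangle:=1+\dist(x_\alpha,x_\beta)$.

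\begin{lemma}\label{lem:algebra}
There are self-adjoint functions $\Gamma_\alpha$ of the operators $n_x$, and real numbers $\kappa_{\alpha\beta}=\kappa_{\beta\alpha}$, such that
\[
[V,h_\alpha]=h_\alpha\Gamma_\alpha\,,\qquad[\Gamma_\alpha,h_\beta]=\kappa_{\alpha\beta}\,h_\beta\,,\qquad\sum_\beta\langle\alpha,\beta\rangle^s\,|\kappa_{\alpha\beta}|\le C\,.
\]
\end{lemma}
\begin{proof}
Regard $V$ as a quadratic polynomial $V(n)$ and set $\Gamma_\alpha:=V(n+\delta_\alpha)-V(n)$. The first identity follows from $n_yh_\alpha=h_\alpha(n_y+\delta_\alpha(y))$. Up to a scalar, $\Gamma_\alpha$ equals $\sum_{x,y}\delta_\alpha(x)v(x,y)n_y$. This gives the second identity with $\kappa_{\alpha\beta}:=\sum_{x,y}\delta_\alpha(x)v(x,y)\delta_\beta(y)$. Since $\delta_\alpha$ has sum zero, it is a sum of boundedly many dipoles $\pm(1_{x+e_i}-1_x)$ located in $B_{r_0}(x_\alpha)$. The bound therefore follows from \eqref{eq:v}.
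\end{proof}

A \emph{vector potential} is a real family $A=(A_\alpha)$ with $A_{\bar\alpha}=-A_\alpha$. Its support is the set of all $x_\alpha$ with $A_\alpha\neq0$, and $\dist(A,A')$ denotes the distance between two supports. We set
\[
|A|:=L\max_\alpha|A_\alpha|\,,\qquad H[A]:=\sum_\alpha\e^{\i A_\alpha}h_\alpha+V\,,\qquad J_A:=\sum_\alpha\i A_\alpha h_\alpha\,.
\]
For $f:\Lambda\to\R$ let $N_f:=\sum_xf(x)n_x$ and $(\dd f)_\alpha:=\sum_yf(y)\delta_\alpha(y)$. As $V$ commutes with $N_f$,
\begin{equation}\label{eq:gauge}
\e^{\i N_f}H[A]\,\e^{-\i N_f}=H[A+\dd f]\,.
\end{equation}
With $\Lip(f):=L\max_{\dist(x,y)=1}|f(x)-f(y)|$ we have $|\dd f|\le C\Lip(f)$.

The two uniform vector potentials are
\[
A^j_\alpha:=\frac1{L_j}\sum_y\delta_\alpha(y)\,(y-x_\alpha)_j\,,\qquad j\in\{1,2\}\,,
\]
where $y-x_\alpha$ is represented in $[-r_0,r_0]^2$. They satisfy $|A^j|\le C$. The Hamiltonian with fluxes $\phi\in\R^2$ is $H(\phi):=H[\phi_1A^1+\phi_2A^2]$, and we write $\partial_j$ for $\partial/\partial\phi_j$. If $f_j(x):=2\pi x_j/L_j$ with $0\le x_j<L_j$, then $\dd f_j=2\pi A^j$ modulo $2\pi$. Hence the commuting unitaries $U_j:=\e^{\i N_{f_j}}$ satisfy
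\begin{equation}\label{eq:period}
H(\phi+2\pi e_j)=U_jH(\phi)U_j^*\,.
\end{equation}

\section{Gapped Coulomb systems}

\begin{definition}\label{def:gapped}
Let $H$ be of Coulomb type, with eigenvalues $E_1\le E_2\le\dots$ counted with multiplicity. Suppose that $E_{q+1}-E_q\ge g>0$, and let $P$ be the spectral projection for $E_1,\dots,E_q$. We call $(H,P)$ a \emph{gapped Coulomb system} of rank $q$, and we put $P^\perp:=1-P$.
\end{definition}

From now on such a system is fixed. For $A$ in a neighbourhood of zero, which may shrink with $L$, the projection continues smoothly to a spectral projection $P[A]$ of $H[A]$. Let $\mE[A]:=\tr(P[A]H[A])$. We only need derivatives of $P$ and $\mE$ at zero, and $\partial_A$ denotes the derivative at zero in the direction $A$.

\begin{definition}\label{def:sigma}
For two vector potentials let
\[
D(A,A'):=\partial_A\partial_{A'}\mE\,,\qquad\Omega(A,A'):=\i\tr\bigl(P\,[\partial_{A'}P,\partial_AP]\bigr)\,.
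\]
The matrix $D(A^i,A^j)/q$ is the \emph{Drude weight}, and the \emph{Hall conductance} is
\[
\sigma:=\frac{2\pi}{q}\,\Omega(A^1,A^2)\,.
\]
\end{definition}

Matrix elements always refer to an orthonormal eigenbasis of $H$. A primed sum runs over all pairs $n\le q<m$, and in such a sum we abbreviate
\[
\w:=E_m-E_n\ge g\,,\qquad z(A,A'):=\overline{(J_A)_{mn}}\,(J_{A'})_{mn}\,.
\]
The operator $\partial_AP$ is off-diagonal with respect to $P$, with $(\partial_AP)_{mn}=-(J_A)_{mn}/\w$ for $n\le q<m$. Together with $\partial_A\mE=\tr(PJ_A)$ and its analogue at nearby points, this gives the Kubo formulas
\begin{equation}\label{eq:kubo}
D(A,A')=-\sum_\alpha A_\alpha A'_\alpha\tr(Ph_\alpha)-2\psum\frac{\Re z(A,A')}{\w}\,,\qquad
\Omega(A,A')=2\psum\frac{\Im z(A,A')}{\w^2}\,.
\end{equation}
Gauge invariance implies
\begin{equation}\label{eq:ward}
D(A,\dd f)=0\qquad\text{and}\qquad\Omega(\dd f,\dd f')=0
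\end{equation}
for all $A,f,f'$. Indeed, \eqref{eq:gauge} shows that $\mE[A+\dd f]=\mE[A]$ and $\partial_{\dd f}P=\i[N_f,P]$. The latter gives $\Omega(\dd f,\dd f')=\i\tr(P[N_{f'},N_f])=0$. Here and below we use that the blocks $PBP$ and $PB'P$ do not contribute to $\tr(P[B,B'])$.

\section{The off-diagonal map}

We use a construction like that of \cite[Section 4]{TW25}, with a Gaussian weight. The resulting map is only approximately off-diagonal, but it tolerates exponential growth in time.

\begin{definition}\label{def:OD}
For $a\ge1$ let
\[
w(t):=\frac{\e^{-t^2/2a^2}}{\sqrt{2\pi}\,a}\,,\qquad W(t):=\operatorname{sgn}(t)\int_{|t|}^\infty w(t')\,\dd t'\,,\qquad\hat w(\w):=\e^{-a^2\w^2/2}\,.
\]
With $\tau^\phi_t(B):=\e^{\i tH(\phi)}B\e^{-\i tH(\phi)}$ we define $\mI_\phi B:=\int_\R W(t)\tau_t^\phi(B)\,\dd t$, and
\[
K_j(\phi):=\mI_\phi\,\partial_jH(\phi)\,,\qquad G_j(\phi):=\int_\R w(t)\,\tau^\phi_t(\partial_jH(\phi))\,\dd t\,.
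\]
The index $\phi$ is dropped when $\phi=0$. The covariant derivative of a $\phi$-dependent operator, and the curvature, are
\[
\nabla_jB:=\partial_jB-\i[K_j,B]\,,\qquad F:=\partial_1K_2-\partial_2K_1-\i[K_1,K_2]\,.
\]
\end{definition}

Formally $\partial_jH=\i[X_j,H]/L_j$ for the position operator $X_j$, so $K_j$ plays the role of $X_j^{\mathrm{OD}}/L_j$ in \cite{TW25}. Since $W'=\delta-w$ as distributions, integration by parts gives the first of the identities
\begin{equation}\label{eq:nablaH}
\nabla_jH=G_j\,,\qquad-\i[F,H]=\nabla_1G_2-\nabla_2G_1\,.
\end{equation}
The second follows from $[\nabla_1,\nabla_2]B=-\i[F,B]$. At $\phi=0$ and for $n\le q<m$ we have
\begin{equation}\label{eq:matrix}
(G_j)_{mn}=\hat w(\w)\,(J_{A^j})_{mn}\,,\qquad(\mI B)_{mn}=\i\,\frac{1-\hat w(\w)}{\w}\,B_{mn}\,.
\end{equation}
Writing $z=z(A,A')$, we obtain
\begin{equation}\label{eq:traces}
\tr\bigl(P\,\i[\mI J_A,J_{A'}]\bigr)=2\psum(1-\hat w)\frac{\Re z}{\w}\,,\qquad
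\tr\bigl(P\,\i[\mI J_{A'},\mI J_A]\bigr)=2\psum(1-\hat w)^2\,\frac{\Im z}{\w^2}\,.
\end{equation}

The next lemma contains the locality estimates for these objects. It does not use the gap, and it is proved in Appendix~\ref{app:loc}.

\begin{lemma}\label{lem:bounds}
There is a constant $C_0>0$ such that for all $a\ge1$, all $\phi\in\R^2$, $j\in\{1,2\}$ and all vector potentials $A,A'$
\begin{align}
\|\nabla_jF\|+\|\nabla_j\nabla_jG_j\|+\|[F,[H(\phi),F]]\|&\le C\e^{C_0a^2}L^{-1}\,,\label{eq:b1}\\
\|[\mI J_A,J_{A'}]\|+\|[\mI J_A,\mI J_{A'}]\|&\le C\e^{C_0a^2}\,|A|\,|A'|\,(1+\dist(A,A'))^{-s}\,.\label{eq:b2}
\end{align}
\end{lemma}

Take $a=1$ and $A'=A$ in \eqref{eq:b2} and in the first identity of \eqref{eq:traces}. Since $1-\hat w(\w)\ge1-\e^{-g^2/2}$, this gives $\sum'|(J_A)_{mn}|^2/\w\le Cq|A|^2$. By the Cauchy--Schwarz inequality we get the sum rule
\begin{equation}\label{eq:sumrule}
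\psum\frac{|z(A,A')|}{\w}\le Cq\,|A|\,|A'|\,,
\end{equation}
which does not involve $a$. For the rest of the note, except in Appendix~\ref{app:loc}, we fix
\[
a^2:=\frac{s\log L}{2C_0}\,,\qquad\gamma:=\min\Bigl\{\frac s2,\frac{sg^2}{4C_0}\Bigr\}\,,\qquad\eps:=L^{-\gamma}\,.
\]
Then $\e^{C_0a^2}L^{-1}\le\e^{C_0a^2}L^{-s}\le\eps$, and $\hat w(\w)\le\eps$ for $\w\ge g$.

The next lemma resembles the displacement of steps in \cite[Theorem 5.2]{TW25}.

\begin{lemma}\label{lem:move}
For all vector potentials $A,A'$, all $f:\Lambda\to\R$ and $j\in\{1,2\}$:
\begin{itemize}
\item[\rm(i)] $\bigl|\Omega(A,A')-\tr\bigl(P\,\i[\mI J_{A'},\mI J_A]\bigr)\bigr|\le Cq\eps|A||A'|$.
\item[\rm(ii)] If $\dist(A,A')\ge L/20$, then $|D(A,A')|+|\Omega(A,A')|\le Cq\eps|A||A'|$.
\item[\rm(iii)] $|D(A,A^j)|\le Cq\eps|A|$ and $|\Omega(\dd f,A^j)|\le Cq\eps\Lip(f)$.
\end{itemize}
In particular, the Drude weight is $\mO(L^{-\gamma})$.
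\end{lemma}
\begin{proof}
Statement (i) follows by comparing \eqref{eq:kubo} with \eqref{eq:traces} and using \eqref{eq:sumrule}. In (ii) the first sum in the formula for $D$ vanishes. The same comparison then gives $D(A,A')=-\tr(P\,\i[\mI J_A,J_{A'}])+\mO(q\eps|A||A'|)$, and both bounds follow from \eqref{eq:b2}.

For (iii), let $I\subset\Z/L_j\Z$ be an arc of length at most $2L_j/3$. Define a function $f_I$ of $x_j$ as follows. On the $L_j/12$-neighbourhood of $I$ it is a continuous branch of $x_j/L_j$. On the remaining arc, whose length is at least $L_j/6$, it interpolates linearly. Then $|A^j-\dd f_I|\le C$, and the support of $A^j-\dd f_I$ has distance at least $L/20$ from the strip $\{x_j\in I\}$.

If $A$ is supported in this strip, then \eqref{eq:ward} and (ii) give
\[
|D(A,A^j)|=|D(A,A^j-\dd f_I)|\le Cq\eps|A|\,.
\]
A general $A$ is the sum of its restrictions to two such strips, which proves the first bound.

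For the second, subtract a constant from $f$, so that $\max|f|\le\Lip(f)$. Choose $\chi:\Lambda\to[0,1]$ with $\Lip(\chi)\le C$ such that $\chi$ and $1-\chi$ are each supported in a strip over an arc of length at most $3L_j/5$. Then $\dd(\chi f)$ is supported in a strip $\{x_j\in I\}$ as above, and $|\dd(\chi f)|\le C\Lip(f)$. By \eqref{eq:ward} we have $\Omega(\dd(\chi f),A^j)=\Omega(\dd(\chi f),A^j-\dd f_I)$, so (ii) applies. The same argument works for $(1-\chi)f$.
\end{proof}

\begin{definition}\label{def:S}
Let $u_j(t)$ be the unitary solution of $\dot u_j(t)=\i K_j(te_j)\,u_j(t)$ with $u_j(0)=1$. The \emph{flux insertion operators} are $S_j:=U_j^*\,u_j(2\pi)$. For a unitary $X$ we write $\Delta(X):=\|P^\perp XP\|_\HS$.
\end{definition}

\begin{lemma}\label{lem:flux}
For $j\in\{1,2\}$ we have $\Delta(S_j)^2\le Cq\eps$. Moreover, the persistent currents satisfy $|\tr(PJ_{A^j})|\le Cq\eps$.
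\end{lemma}
\begin{proof}
For $\phi$ near zero, $P(\phi)$ commutes with $H(\phi)$, so that $\tr(PG_j)=\tr(P\partial_jH)=\partial_j\mE$. Differentiating this at zero gives
\[
D(A^j,A^j)=\tr(P\,\nabla_jG_j)+\tr\bigl((\nabla_jP)\,G_j\bigr)\,.
\]
The operator $\nabla_jP$ is off-diagonal, and $(\nabla_jP)_{mn}=-\hat w(\w)(J_{A^j})_{mn}/\w$ by \eqref{eq:matrix}. So the last trace equals $-2\sum'\hat w^2|(J_{A^j})_{mn}|^2/\w$, which is $\mO(q\eps)$ by \eqref{eq:sumrule}. Lemma~\ref{lem:move} now yields $\tr(P\nabla_jG_j)=\mO(q\eps)$ at $\phi=0$.

Consider $m(t):=\tr\bigl(P\,u_j(t)^*H(te_j)u_j(t)\bigr)$, where $P$ is the projection at zero flux. Derivatives of $u_j^*Bu_j$ are given by $u_j^*(\nabla_jB)u_j$. Thus $m'(0)=\tr(PJ_{A^j})$ and $m''(0)=\mO(q\eps)$, while $|m'''(t)|\le Cq\eps$ for all $t$ by \eqref{eq:b1}. Taylor's formula gives
\begin{equation}\label{eq:taylor}
m(\pm2\pi)-m(0)=\pm2\pi\tr(PJ_{A^j})+\mO(q\eps)\,.
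\end{equation}
By \eqref{eq:period}, $m(\pm2\pi)=\tr(P_\pm H)$ for the rank $q$ projections $P_\pm:=X_\pm PX_\pm^*$, where $X_\pm:=U_j^{\mp1}u_j(\pm2\pi)$. Since $(H-E_q)P\le0$ and $(H-E_q)P^\perp\ge gP^\perp$, we have
\[
m(\pm2\pi)-m(0)=\tr\bigl((P_\pm-P)(H-E_q)\bigr)\ge g\tr(P_\pm P^\perp)=g\,\Delta(X_\pm)^2\ge0\,.
\]
Both left-hand sides of \eqref{eq:taylor} are therefore nonnegative, and their sum is $\mO(q\eps)$. So each of them is $\mO(q\eps)$. As $X_+=S_j$, both claims follow.
\end{proof}

\section{Main results}

We begin with the quantization theorem. For a unitary $X$, let $\det_PX$ denote the determinant of $PXP$ on the range of $P$.

\begin{theorem}\label{thm:main}
There are constants $C,c,\gamma>0$ such that for every gapped Coulomb system of rank $q$ there is an integer $p$ with
\[
\Bigl|\,\sigma-\frac pq\,\Bigr|\le C\,L^{-\gamma}\,.
\]
If $q\le cL^\gamma$, then $p$ is unique. It is then constant along every continuous path of gapped Coulomb systems with fixed $\Lambda,N,q,\nu,r_0,M,s,g$.
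\end{theorem}
\begin{proof}
We have to show that $\dist(q\sigma,\Z)\le Cq\eps$. This is trivial unless $q\eps$ is smaller than a constant of our choice, which we therefore assume.

Let $X:=\e^{-4\pi^2\i F(0)}$. The Chern--Simons Lemma~\ref{lem:CS} states that
\[
\|S_1S_2-S_2S_1X\|\le C\eps\,.
\]
Lemma~\ref{lem:flux} gives $\Delta(S_j)^2\le Cq\eps$. Lemma~\ref{lem:F} and Lemma~\ref{lem:det}(iv) give
\[
\Delta(X)^2\le Cq\eps\qquad\text{and}\qquad{\det}_PX=\e^{2\pi\i q\sigma}+\mO(q\eps)\,.
\]
We apply $\det_P$ to $S_1S_2$ and to $S_2S_1X$. By Lemma~\ref{lem:det}(i) and (ii),
\[
{\det}_PS_1\,{\det}_PS_2\,\bigl(1-\e^{2\pi\i q\sigma}\bigr)=\mO(q\eps)\,.
\]
Lemma~\ref{lem:det}(iii) shows that $|\det_PS_j|\ge1/2$ when $q\eps$ is small. Hence $|1-\e^{2\pi\i q\sigma}|\le Cq\eps$, which proves the first claim.

If $Cq\eps<1/2$, then only one integer lies within $Cq\eps$ of $q\sigma$. Since $\sigma$ is continuous along a gapped path, this integer cannot jump.
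\end{proof}

In particular, for a sequence of tori with fixed $q$ and a uniform gap, every accumulation point of the Hall conductances lies in $\frac1q\Z$. For a unique ground state it is an integer.

Adding $\dd f_j$ to $A^j$ redistributes the voltage drop around the torus. It can, for example, concentrate the drop in a step whose width is a fixed fraction of $L$. The next theorem shows that this does not affect the conductance, and that the commutator formula of \cite{TW25} remains valid.

\begin{theorem}\label{thm:indep}
Let $(H,P)$ be a gapped Coulomb system. Let $\tilde A^j:=A^j+\dd\tilde f_j$, where $\Lip(\tilde f_j)\le\ell$ for some $\ell\ge1$. Then
\[
\sigma=\frac{2\pi}q\,\Omega(\tilde A^1,\tilde A^2)+\mO(\ell L^{-\gamma})
=\frac{2\pi}q\tr\bigl(P\,\i[\mI J_{\tilde A^2},\mI J_{\tilde A^1}]\bigr)+\mO(\ell^2L^{-\gamma})\,.
\]
\end{theorem}
\begin{proof}
The form $\Omega$ is bilinear and antisymmetric, and $\Omega(\dd\tilde f_1,\dd\tilde f_2)=0$ by \eqref{eq:ward}. The two mixed terms are bounded by Lemma~\ref{lem:move}(iii). The second equality is Lemma~\ref{lem:move}(i).
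\end{proof}

So far $\sigma$ has been defined by the Kubo formula. We now identify it with the response to inserting a whole flux quantum. Fix a smooth function $\vartheta:\R\to\R$ that equals $0$ on $(-\infty,0]$ and $2\pi$ on $[1,\infty)$. For $0<\eta\le1$ put $\varphi(t):=\vartheta(\eta t)$, and let $\rho_t$ be the evolution of $\rho_0=P/q$ under $H(\varphi(t)e_1)$. The operator $-\partial_2H$ is the current across a horizontal circle, averaged over the position of the circle. The transported charge is therefore
\[
Q_\eta:=-\int_0^{1/\eta}\tr\bigl(\rho_t\,\partial_2H(\varphi(t)e_1)\bigr)\,\dd t\,.
\]
No gap is assumed for $t>0$.

\begin{theorem}\label{thm:pump}
There is a constant $c>0$ such that for every gapped Coulomb system, every $k\in\N$ and all $\eta$ with $1\le1/\eta\le c\log L$
\[
|Q_\eta-\sigma|\le C_k\,\eta^k\,,
\]
where $C_k$ depends also on $k$ and $\vartheta$.
\end{theorem}
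\begin{proof}
For $\lambda\in[0,1]$ let $\theta^\lambda_t$ be the Heisenberg evolution generated by $H^\lambda_t:=H(\lambda\varphi(t)e_1)$. Set
\[
I_\lambda(t):=\tr\bigl(P\,\theta^\lambda_t(\partial_2H(\lambda\varphi(t)e_1))\bigr)\,,
\]
so that $qQ_\eta=-\int_0^{1/\eta}I_1(t)\,\dd t$. Duhamel's formula reads
\begin{equation}\label{eq:duhamel}
\partial_\lambda\theta_t^\lambda(B)=\theta_t^\lambda(\partial_\lambda B)+\i\int_0^t\bigl[\theta^\lambda_{t'}(\partial_\lambda H^\lambda_{t'}),\theta^\lambda_t(B)\bigr]\,\dd t'\,.
\end{equation}
Applying it twice expresses $\partial_\lambda^2I_\lambda$ through at most two time integrals of iterated commutators, each containing three flux derivatives of $H$ in total. Lemma~\ref{lem:nested} gives
\[
|\partial^2_\lambda I_\lambda(t)|\le Cq\,\eta^{-2}\,\e^{6\mu/\eta}L^{-1}\le Cq\,\eta^{-2}L^{-1/2}
\]
if $c=1/(12\mu)$. Moreover, $I_0(t)=\tr(PJ_{A^2})=\mO(q\eps)$ by Lemma~\ref{lem:flux}.

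It remains to compute the linear term. With $z=z(A^1,A^2)$, formula \eqref{eq:duhamel} and an integration by parts yield
\begin{align*}
\partial_\lambda I_\lambda(t)\big|_{\lambda=0}
&=\varphi(t)\tr\bigl(P\,\partial_1\partial_2H(0)\bigr)-2\psum\Im\Bigl(z\int_0^t\varphi(t')\,\e^{\i\w(t-t')}\,\dd t'\Bigr)\\
&=\varphi(t)\,D(A^1,A^2)+2\psum\Im\Bigl(\frac{\i z}{\w}\int_0^t\dot\varphi(t')\,\e^{\i\w(t-t')}\,\dd t'\Bigr)\,.
\end{align*}
The first term is $\mO(q\eps)$ by Lemma~\ref{lem:move}. The integral of the second over $[0,1/\eta]$ equals
\[
2\psum\frac{\Im\bigl(z\,(R(\w)-2\pi)\bigr)}{\w^2}\,,\qquad R(\w):=\int_0^1\vartheta'(y)\,\e^{\i\w(1-y)/\eta}\,\dd y\,.
\]
As $\vartheta'$ is smooth and supported in $[0,1]$, we have $|R(\w)|\le C_k\eta^k$ for $\w\ge g$. By \eqref{eq:kubo} and \eqref{eq:sumrule} the last sum is thus $-q\sigma$ up to an error $C_kq\eta^k$. Altogether,
\[
|Q_\eta-\sigma|\le C_k\bigl(\eta^k+\eta^{-1}L^{-\gamma}+\eta^{-3}L^{-1/2}\bigr)\,,
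\]
and the claim follows from $L\ge\e^{1/(c\eta)}$.
\end{proof}

Our last theorem is the Lieb--Schultz--Mattis constraint. It applies to ordinary as well as to magnetic translations.

\begin{theorem}\label{thm:lsm}
Let $(H,P)$ be a gapped Coulomb system of rank $q\le cL^\gamma$, where $c>0$ is a sufficiently small constant. Suppose that a unitary $T$ commutes with $V$ and satisfies $Tn_xT^*=n_{x+e_1}$ and $T\Phi_xT^*=\Phi_{x+e_1}$ for all $x$. Then
\[
\frac{qN}{L_1}\in\Z\,.
\]
\end{theorem}
\begin{proof}
Conjugation by $T$ permutes the $h_\alpha$ and preserves the numbers $A^j_\alpha$. So $T$ commutes with all $H(\phi)$, and hence with $P$ and $u_1(2\pi)$. On the other hand $TU_1T^*=\e^{-2\pi\i N/L_1}U_1$. It follows that $TS_1T^*=\e^{2\pi\i N/L_1}S_1$, and therefore
\[
{\det}_PS_1=\e^{2\pi\i qN/L_1}\,{\det}_PS_1\,.
\]
By Lemma~\ref{lem:flux} and Lemma~\ref{lem:det}(iii), the determinant is nonzero if $c$ is small.
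\end{proof}

For example, consider translation invariant Hamiltonians of Coulomb type with $N=L_1L_2/2$ and $L_2$ odd. Then $E_2-E_1$ must tend to zero as $L\to\infty$.

\appendix

\section{Locality of the Coulomb dynamics}\label{app:loc}

We measure locality through commutators with the hopping terms and with the field operators of Lemma~\ref{lem:algebra}. Let $Z$ run through the list of all $h_\alpha$ and all $\Gamma_\alpha$, and define recursively
\[
\|B\|_0:=\|B\|\,,\qquad\|B\|_{k+1}:=\|B\|+\sum_Z\|[Z,B]\|_k\,.
\]
These norms increase with $k$. Induction on $k$ gives
\begin{equation}\label{eq:leibniz}
\|BB'\|_k\le2^k\|B\|_k\|B'\|_k\,,\qquad\|h_\alpha\|_k\le C_k\,.
\end{equation}
The first bound uses the Leibniz rule. The second uses the first, Lemma~\ref{lem:algebra}, and the fact that $[h_\alpha,h_\beta]=0$ unless $\dist(x_\alpha,x_\beta)\le2r_0$.

Let $t\mapsto A(t)$ be a continuous path of vector potentials and $H_t:=H[A(t)]$. If $\i\dot U(t)=H_tU(t)$ and $U(0)=1$, we call $\theta_t(B):=U(t)^*BU(t)$ an \emph{evolution} over the time $t$.

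\begin{lemma}\label{lem:LR}
For each $k\in\N_0$ there is a constant $\mu_k$, and there is a constant $\mu'$, such that every evolution satisfies
\begin{align}
\|\theta_t^{\pm1}(B)\|_k&\le\e^{\mu_k|t|}\,\|B\|_k\,,\label{eq:LR1}\\
\sum_\alpha\langle\alpha,\beta\rangle^s\,\|[h_\alpha,\theta_t^{-1}(h_\beta)]\|&\le C\,\e^{\mu'|t|}\,.\label{eq:LR2}
\end{align}
\end{lemma}
\begin{proof}
We prove the following stronger form of \eqref{eq:LR1} by induction on $k$. For all $k,r\in\N_0$ there is a constant $\mu_{k,r}$ such that, whenever $\Gamma=\Gamma_{\beta_1}+\dots+\Gamma_{\beta_r}$ and
\begin{equation}\label{eq:ode}
\dot Y=-\i[H_t,Y]+\i Y\Gamma\,,
\end{equation}
we have $\|Y(t)\|_k\le\e^{\mu_{k,r}|t-t'|}\|Y(t')\|_k$ for all $t,t'$. The case $r=0$ is \eqref{eq:LR1}.

Equation \eqref{eq:ode} is solved by multiplying with unitaries from the left and from the right, since $H_t$ and $H_t+\Gamma$ are self-adjoint. So the claim holds for $k=0$, however large $\|\Gamma\|$ may be.

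For the induction step put $Y_Z:=[Z,Y]$. Then
\[
\dot Y_Z=-\i[H_t,Y_Z]+\i Y_Z\Gamma-\i[[Z,H_t],Y]+\i Y[Z,\Gamma]\,.
\]
If $Z=\Gamma_\alpha$, Lemma~\ref{lem:algebra} turns this into
\[
\dot Y_Z=-\i[H_t,Y_Z]+\i Y_Z\Gamma+R_Z\,,\qquad R_Z:=-\i\sum_\beta\e^{\i A_\beta(t)}\kappa_{\alpha\beta}\,[h_\beta,Y]\,.
\]
If $Z=h_\alpha$, we use $[h_\alpha,V]=-h_\alpha\Gamma_\alpha$ and $[h_\alpha\Gamma_\alpha,Y]=h_\alpha[\Gamma_\alpha,Y]+Y_Z\Gamma_\alpha$ to find
\begin{align*}
\dot Y_Z&=-\i[H_t,Y_Z]+\i Y_Z(\Gamma+\Gamma_\alpha)+R_Z\,,\\
R_Z&:=\i h_\alpha[\Gamma_\alpha,Y]-\i\sum_\beta\e^{\i A_\beta(t)}[[h_\alpha,h_\beta],Y]-\i\sum_{l=1}^r\kappa_{\beta_l\alpha}\,Yh_\alpha\,.
\end{align*}
The large operator $\Gamma_\alpha$ has thus been absorbed into an equation of the form \eqref{eq:ode}, with $r+1$ in place of $r$. In the middle term only $\beta$ with $\dist(x_\alpha,x_\beta)\le2r_0$ contribute, and
\[
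[[h_\alpha,h_\beta],Y]=[h_\alpha,[h_\beta,Y]]-[h_\beta,[h_\alpha,Y]]\,.
\]
Hence \eqref{eq:leibniz} and Lemma~\ref{lem:algebra} give $\sum_Z\|R_Z\|_k\le C_{k,r}\|Y\|_{k+1}$.

Let $\bar\mu:=\max\{\mu_{k,r},\mu_{k,r+1}\}$. We apply Duhamel's formula and the induction hypothesis to each $Y_Z$, sum over $Z$, and add the conserved quantity $\|Y\|$. For $t\ge t'$ this gives
\[
\|Y(t)\|_{k+1}\le\e^{\bar\mu(t-t')}\|Y(t')\|_{k+1}+C_{k,r}\int_{t'}^t\e^{\bar\mu(t-t'')}\|Y(t'')\|_{k+1}\,\dd t''\,.
\]
By Gr\"onwall's inequality we may take $\mu_{k+1,r}:=\bar\mu+C_{k,r}$. The case $t<t'$ is the same.

For \eqref{eq:LR2} take $r=0$ and $Y(t)=\theta_t^{-1}(h_\beta)$. Give $Z\in\{h_\alpha,\Gamma_\alpha\}$ the weight $\langle Z\rangle:=\langle\alpha,\beta\rangle^s$, and let $y(t):=\sum_Z\langle Z\rangle\|Y_Z(t)\|$. Lemma~\ref{lem:algebra} gives $y(0)\le C$. Together with the formulas for $R_Z$ and the inequality $\langle\alpha,\beta\rangle\le\langle\alpha,\alpha'\rangle\langle\alpha',\beta\rangle$, it also gives $\sum_Z\langle Z\rangle\|R_Z\|\le Cy$. Thus $y(t)\le y(0)+C\bigl|\int_0^ty\bigr|$, and Gr\"onwall's inequality finishes the proof.
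\end{proof}

From now on $\mu:=\max\{1,\mu',\mu_0,\dots,\mu_3\}$.

\begin{lemma}\label{lem:nested}
Let $l\le4$. For $i=1,\dots,l$ let $\theta^{(i)}$ be an evolution over the time $t_i$, and let $B_i$ be a flux derivative of $H(\phi)$ of order $k_i\in\{1,\dots,4\}$, taken at an arbitrary point. Then every iterated commutator in which each of $\theta^{(1)}(B_1),\dots,\theta^{(l)}(B_l)$ occurs once has norm at most
\[
C\,L^{2-(k_1+\dots+k_l)}\,\e^{2\mu(|t_1|+\dots+|t_l|)}\,.
\]
\end{lemma}
\begin{proof}
Since $V$ does not depend on $\phi$, we have $B_i=\sum_\alpha b_{i,\alpha}h_\alpha$ with $|b_{i,\alpha}|\le CL^{-k_i}$. Therefore
\[
\|B_i\|_3\le CL^{2-k_i}\qquad\text{and}\qquad\|[B_i,B]\|_k\le CL^{-k_i}\|B\|_{k+1}\quad\text{for all }B\,.
\]
For $\theta=\theta^{(i)}$ we write $[\theta(B_i),B]=\theta([B_i,\theta^{-1}(B)])$ and use \eqref{eq:LR1} twice. For $k\le2$ this gives
\[
\|[\theta^{(i)}(B_i),B]\|_k\le CL^{-k_i}\,\e^{2\mu|t_i|}\,\|B\|_{k+1}\,.
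\]
Iterating proves the claim for commutators nested to the right. By the Jacobi identity, every other bracketing is a signed sum of boundedly many of these.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bounds}]
Say that a $\phi$-dependent operator has \emph{order} $k$ if it is a finite sum of time integrals of iterated commutators of operators $\tau^\phi_t(B)$, where each $B$ is a flux derivative of $H(\phi)$ and each commutator contains $k$ derivatives in total. The operators $K_j$ and $G_j$ have order one. Orders add under commutators, and $\partial_j$ raises the order by one, because
\[
\partial_j\tau_t^\phi(B)=\tau^\phi_t(\partial_jB)+\i\int_0^t[\tau_{t'}^\phi(\partial_jH),\tau^\phi_t(B)]\,\dd t'\,.
\]
So $F$ has order two, and $\nabla_jF$ and $\nabla_j\nabla_jG_j$ have order three. By \eqref{eq:nablaH}, $[F,[H,F]]$ has order four.

Each of the resulting terms has at most four time variables. Every variable either carries a weight $w$ or $W$, or runs between zero and another variable. It is thus bounded in modulus by a weighted variable. Both weights are bounded by $\e^{-t^2/2a^2}$. By Lemma~\ref{lem:nested}, a term of order $k\le4$ therefore has norm at most
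\[
CL^{2-k}\Bigl(\int_\R(1+|t|)^3\,\e^{8\mu|t|-t^2/2a^2}\,\dd t\Bigr)^4\le CL^{2-k}\,\e^{C_0a^2}
\]
for a suitable constant $C_0$. This proves \eqref{eq:b1}.

For \eqref{eq:b2}, we sum \eqref{eq:LR2} over the $\mO(L^2)$ indices $\beta$ with $A_\beta\ne0$ and obtain
\[
\|[\tau_t(J_A),\tau_{t'}(J_{A'})]\|=\|[\tau_{t-t'}(J_A),J_{A'}]\|\le C\,|A|\,|A'|\,\frac{\e^{\mu(|t|+|t'|)}}{(1+\dist(A,A'))^s}\,.
\]
Integration against $W$ gives the claim.
\end{proof}

\section{Chern--Simons lemma}

In \cite[Appendix B]{TW25} the expectation of the double commutator is shown to be constant along locally generated automorphisms. Here the curvature operator itself is almost constant under transport in flux space, and this determines the holonomy.

\begin{lemma}\label{lem:CS}
We have $\bigl\|S_1S_2-S_2S_1\,\e^{-4\pi^2\i F(0)}\bigr\|\le C\eps$.
\end{lemma}
\begin{proof}
For $\phi\in[0,2\pi]^2$ let $u(\phi)$ be the transport first along the $\phi_1$-axis and then in the $\phi_2$-direction. That is, $u(\phi_1,0)=u_1(\phi_1)$ and $\partial_2u=\i K_2u$. Differentiating along this path and using \eqref{eq:b1}, we find
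\[
\|u(\phi)^*F(\phi)u(\phi)-F(0)\|\le C\eps\,.
\]
The transformed connection $\tilde K_j:=u^*K_ju+\i u^*\partial_ju$ has curvature $u^*Fu$. It satisfies $\tilde K_2=0$ and $\tilde K_1(\phi_1,0)=0$. Hence $\partial_2\tilde K_1=-u^*Fu$, and
\[
\|\tilde K_1(\phi_1,2\pi)+2\pi F(0)\|\le C\eps\,.
\]
Let $y$ be the transport along the upper edge of the square, so that $\dot y(t)=\i K_1(t,2\pi)y(t)$ and $y(0)=1$. Then $\tilde y(t):=u(t,2\pi)^*y(t)u(0,2\pi)$ solves $\dot{\tilde y}=\i\tilde K_1(t,2\pi)\tilde y$ with $\tilde y(0)=1$. Consequently
\[
\|\tilde y(2\pi)-\e^{-4\pi^2\i F(0)}\|\le C\eps\,.
\]
It remains to identify $\tilde y(2\pi)$. By \eqref{eq:period} we have $K_i(\phi+2\pi e_j)=U_jK_i(\phi)U_j^*$. Since $u_j(2\pi)=U_jS_j$, this gives
\begin{align*}
u(2\pi,2\pi)&=U_1u_2(2\pi)U_1^*\,u_1(2\pi)=U_1U_2S_2S_1\,,\\
y(2\pi)\,u(0,2\pi)&=U_2u_1(2\pi)U_2^*\,u_2(2\pi)=U_2U_1S_1S_2\,.
\end{align*}
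As $U_1$ and $U_2$ commute, $S_1S_2=S_2S_1\,\tilde y(2\pi)$.
\end{proof}

\begin{lemma}\label{lem:F}
We have $\|P^\perp F(0)P\|_\HS^2\le Cq\eps$ and $|2\pi\tr(PF(0))+q\sigma|\le Cq\eps$.
\end{lemma}
\begin{proof}
All operators are taken at $\phi=0$. The first bound follows from \eqref{eq:b1} and
\[
\tr\bigl(P[F,[H,F]]\bigr)=2\psum\w\,|F_{mn}|^2\ge2g\,\|P^\perp FP\|_\HS^2\,.
\]
For the second, note that $\tr(P(\phi)K_j(\phi))=0$ for $\phi$ near zero, because $W$ is odd. Hence $\tr(P\partial_iK_j)=-\tr((\partial_iP)K_j)$. With $z=z(A^1,A^2)$, formulas \eqref{eq:matrix} and \eqref{eq:traces} give
\[
\tr(P\partial_1K_2)=-\tr(P\partial_2K_1)=-2\psum(1-\hat w)\frac{\Im z}{\w^2}\,,\qquad
\tr\bigl(P\,\i[K_2,K_1]\bigr)=2\psum(1-\hat w)^2\,\frac{\Im z}{\w^2}\,.
\]
Adding the three contributions, we get $\tr(PF)=-2\sum'(1-\hat w^2)\Im z/\w^2$. By \eqref{eq:kubo} and \eqref{eq:sumrule}, this equals $-\Omega(A^1,A^2)+\mO(q\eps)$.
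\end{proof}

\begin{lemma}\label{lem:det}
Let $X,X'$ be unitary and $B$ self-adjoint. Then:
\begin{itemize}
\item[\rm(i)] $|\det_PX-\det_PX'|\le q\,\|X-X'\|$.
\item[\rm(ii)] $\Delta(XX')\le\Delta(X)+\Delta(X')$ and $|\det_P(XX')-\det_PX\det_PX'|\le\Delta(X)\Delta(X')$.
\item[\rm(iii)] $|\det_PX|^2\ge1-\Delta(X)^2$.
\item[\rm(iv)] $\Delta(\e^{-\i B})\le\|P^\perp BP\|_\HS$ and $|\det_P\e^{-\i B}-\e^{-\i\tr(PB)}|\le\|P^\perp BP\|_\HS^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Contractions $Y,Y'$ on the range of $P$ satisfy $|\det Y-\det Y'|\le\|Y-Y'\|_{\tr}$. To see this, differentiate the determinant along the segment between them and use that the adjugate of a contraction is a contraction. This proves (i).

Unitarity gives $\|PXP^\perp\|^2_\HS=q-\|PXP\|_\HS^2=\Delta(X)^2$. Statement (ii) now follows by inserting $P+P^\perp$ between $X$ and $X'$.

For (iii), write $|\det_PX|^2=\det(P-PX^*P^\perp XP)$, and use $\prod_i(1-\lambda_i)\ge1-\sum_i\lambda_i$ for $\lambda_i\in[0,1]$.

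For (iv), let $X_t:=\e^{-\i tB}$. Then
\begin{align*}
\i\partial_t(P^\perp X_tP)&=P^\perp BP^\perp\cdot P^\perp X_tP+P^\perp BP\cdot PX_tP\,,\\
\i\partial_t(PX_tP)&=PBP\cdot PX_tP+PBP^\perp\cdot P^\perp X_tP\,.
\end{align*}
Duhamel's formula for the first equation gives $\Delta(X_t)\le t\|P^\perp BP\|_\HS$. For the second it then gives $\|PX_1P-P\e^{-\i PBP}\|_{\tr}\le\|P^\perp BP\|^2_\HS$, and the claim follows from the determinant bound above.
\end{proof}

\end{document}
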